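# Divergence of constant mean curvature graphs in every dimension: a sharp universal estimate for the Gauss map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gauss map of a constant mean curvature graph, viewed as a map on the base domain, satisfies an interior weak-$L^8$ gradient estimate whose constant depends only on the dimension. The estimate is sharp. It extends Mazet's theorem on divergence lines to all dimensions, with a rectifiable exceptional set of codimension 8, and makes the planar theorem quantitative. The main step is a Naber–Valtorta estimate for an entire nested family of minimizing boundaries.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a domain, $n\ge2$, and let $H\in\mathbb R$. We consider smooth solutions of
$$\operatorname{div}\frac{Du}{\sqrt{1+|Du|^2}}=nH \tag{1}$$
and their Gauss maps
$$N_u=\frac{(-Du,1)}{\sqrt{1+|Du|^2}}:\Omega\to S^n .$$
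Horizontal vectors of $\mathbb R^{n+1}$ are identified with vectors of $\mathbb R^n$.

### Previous results

Mazet [Ma] proved the following for $n=2$ and $H>0$. If the normals of a sequence of solutions converge at one point to a horizontal vector, then they converge along a whole circular arc of curvature $2H$ to the normal of that arc. Such *divergence lines* have since been studied over other surfaces, for example in [MRR, DMN].

In higher dimensions, the strongest result of this kind that I know is due to Eichmair and Metzger [EM]. For $n\le7$, the horizontal parts of the normals are equicontinuous, also for prescribed mean curvature over Riemannian manifolds. Equicontinuity is false for $n\ge8$.

Two results on singular minimizers are relevant for $n\ge 8$.

* For a *single* minimizing hypersurface in $\mathbb R^m$, Naber and Valtorta [NV2] proved that the singular set is $(m-8)$-rectifiable, and that the $r$-neighbourhood of the points of regularity scale at most $r$ has volume $O(r^8)$. See [AMM] for prescribed mean curvature. Applied to a graph and projected to $\Omega$, this gives only $O((1+\operatorname{osc}u)r^7)$, which degenerates along a divergent sequence.
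* For a *family* of disjoint minimizing boundaries, Chodosh, Mantoulidis and Schulze [CMS] proved that the union of the singular sets has Hausdorff dimension at most $m-8$. This gives neither a measure bound nor rectifiability.

### New results

**Theorem 1 (universal estimate).** If $u$ solves (1) and $B_{2R}\subset\Omega$, then
$$\big|\{x\in B_R:\ |DN_u(x)|>t\}\big|\le C(n)\,R^{n-8}\,t^{-8}\qquad\text{for all }t>0. \tag{2}$$
For $n\le7$ one has $|DN_u|\le C/\operatorname{dist}(\cdot,\partial\Omega)$.

For each $n\ge8$, already when $H=0$, the exponent $8$ cannot be increased, and there is no universal bound for $\|DN_u\|_{L^8(B_R)}$.

No bound on $u$ or $Du$ is assumed.

**Theorem 2 (divergence in all dimensions).** Let $(u_j)$ be any sequence of solutions of (1) on $\Omega$. After passing to a subsequence, there are a relatively closed set $Z\subset\Omega$ and a locally Lipschitz map $N:\Omega\setminus Z\to S^n$ with the following properties. Put $\mathcal D=Z\cup\{N\cdot e_{n+1}=0\}$.

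1. $N_{u_j}\to N$ locally uniformly on $\Omega\setminus Z$, and weakly in $W^{1,p}_{\rm loc}(\Omega)$ for $1<p<8$. The limit satisfies (2).
2. $Z$ is empty for $n\le7$, locally finite for $n=8$, and $(n-8)$-rectifiable for $n\geq 9$. If $B_{2R}\subset\Omega$, then $|B_r(Z)\cap B_R|\le C(n)R^{n-8}r^8$.
3. On each component of $\Omega\setminus\mathcal D$, the $u_j$ converge smoothly after subtracting constants.
4. $\mathcal D\setminus Z$ is dense in $\mathcal D$. It is a disjoint union of connected smooth hypersurfaces, properly embedded in $\Omega\setminus Z$, with unit normal $N$ and mean curvature vector $nHN$.

For each $n\ge8$, the set $Z$ can contain an $(n-8)$-plane.

Here $B_r(Z)$ is the $r$-neighbourhood of $Z$, and the mean curvature vector is the trace of the second fundamental form.

**Theorem 3 (quantitative divergence lines).** Let $n=2$ and let $u$ solve (1). Let $c:[0,l]\to\Omega$ be a unit speed arc with unit normal $\nu$ and $c''=2H\nu$. Put $e(s)=|N_u(c(s))-\nu(s)|$. Then, with an absolute constant $C$,
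$$\Big|\log\frac{e(l)}{e(0)}\Big|\le C\int_0^l\frac{ds}{\operatorname{dist}(c(s),\partial\Omega)} .$$

Mazet's theorem says that $e(0)\to0$ implies $e(l)\to0$. Theorem 3 shows that the two quantities are always comparable.

The statements for $n\le7$ could also be derived from classical curvature estimates and the Harnack argument used for minimal laminations in [So, Ba]. The main new content is the case $n\ge8$, which rests on the next two theorems.

Call $E$ an *$h$-minimizer* in an open set $U\subset\mathbb R^m$ if it minimizes $\operatorname{Per}(E)+h|E|$ under compactly supported changes. For $y\in\partial E$, the *regularity scale* $\mathbf r(E,y)$ is the supremum of the $r$ such that $B_r(y)\subset U$ and $\partial E\cap B_r(y)$ is smooth with $|A|\le1/r$. It is $0$ at singular points. A family of sets is *nested* if it is totally ordered by inclusion.

**Theorem 4 (nested families).** Let $\mathcal F$ be a nested family of $h$-minimizers in $B_2\subset\mathbb R^m$, with $|h|\le1$. Put
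$$\mathcal S_r=\{y\in B_1:\ y\in\partial E\text{ and }\mathbf r(E,y)\le r\text{ for some }E\in\mathcal F\}.$$
Then $|B_r(\mathcal S_r)|\le C(m)r^8$ for $0<r\le1$. For $m\geq 8$, the set $\mathcal S_0$ is $(m-8)$-rectifiable.

Thus the whole family obeys the same bound as one of its members.

**Theorem 5 (Liouville theorem).** Let $K_0\subset\mathbb R^8$ be any nonflat perimeter-minimizing cone, and let $K=K_0\times\mathbb R^k$, $k\ge1$. Let $E\ne K$ be a $0$-minimizer in $\mathbb R^{8+k}$ that is nested with $K$ and has nonempty boundary. Then $\partial E=S\times\mathbb R^k$, where $S$ is a leaf of the Hardt–Simon foliation. In particular $\partial E$ is smooth.

Simon [Si3] and Edelen–Székelyhidi [ES] proved Liouville theorems of this type for strictly stable, strictly minimizing cross-sections of any dimension. We need every minimizing cone in $\mathbb R^8$, so we cannot make either strictness assumption.

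## 2. Tools

We use open representatives of minimizers, and $\nu$ denotes the outer normal. An *entire minimizer* is a $0$-minimizer in $\mathbb R^m$. Facts (F1)–(F3) are standard [Si1, Mag].

**(F1) Monotonicity.** For $y\in\partial E$ and $B_r(y)\subset U$, put
$$\theta_E(y,r)=e^{|h|r}\,\frac{\mathcal H^{m-1}(\partial E\cap B_r(y))}{\omega_{m-1}r^{m-1}} .$$
If $|h|r\le1$, then $1\le\theta_E(y,r)\le\Theta_m$, a dimensional constant. For $s<r$,
$$\theta_E(y,r)-\theta_E(y,s)\ge\frac1{\omega_{m-1}}\int_{\partial E\cap B_r(y)\setminus B_s(y)}\frac{|(z-y)\cdot\nu|^2}{|z-y|^{m+1}} .$$

**(F2) Compactness.** If $h_j\to h$, a sequence of $h_j$-minimizers subconverges in $L^1_{\rm loc}$ to an $h$-minimizer. The boundaries converge as measures and locally in Hausdorff distance. Near regular points of the limit they converge smoothly, with multiplicity one. If $y_j\in\partial E_j$ tend to an interior point $y$, then $y$ is singular exactly when $\mathbf r(E_j,y_j)\to0$.

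**(F3) Regularity.** The singular set has dimension at most $m-8$. So does the space of translations preserving a nonflat minimizing cone. A point at which $\partial E$ is touched from one side by a smooth hypersurface is regular.

**(F4) Maximum principle.** The regular part of the boundary of an entire minimizer is connected [BG]. Two nested entire minimizers whose boundaries meet are equal [Si2].

**(F5) Harnack inequality.** Consider two ordered, smoothly small normal graphs over a connected hypersurface, with the same constant mean curvature. Their difference solves a homogeneous linear elliptic equation close to the Jacobi equation $\Delta\phi+|A|^2\phi=0$. On a compact subset, the difference and its derivatives are therefore bounded by a constant times its absolute value at any point of that subset.

For a measure $\mu$ on $\mathbb R^m$ and $1\le k<m$, put
$$\beta_\mu(x,t)^2=\inf_V\ t^{-k-2}\int_{B_t(x)}\operatorname{dist}(y,V)^2\,d\mu(y),$$
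where $V$ ranges over affine $k$-planes.

**(R1) Discrete Reifenberg theorem** ([NV1], in the form of [Mi, Theorem 1.1]). Let $B_{r_i}(y_i)\subset B_2$ be disjoint, and let $\mu=\sum\omega_kr_i^k\delta_{y_i}$. Suppose that
$$r^{-k}\int_{B_r(x)}\int_0^r\beta_\mu(y,s)^2\,\frac{ds}s\,d\mu(y)\le J\qquad\text{for all }B_r(x)\subset B_2.$$
Then $\mu(B_1)\le C(m)\max(1,J^{1/2})$.

**(R2) Rectifiability** [AT]. Let $\mu$ be the restriction of $\mathcal H^k$ to a Borel set of finite $\mathcal H^k$-measure. If $\int_0^1\beta_\mu(x,t)^2\,dt/t<\infty$ for $\mu$-almost every $x$, then the set is $k$-rectifiable.

## 3. Proof of Theorem 5

The use of barriers built from Hardt–Simon leaves follows [ES]. Our barrier needs no precise asymptotics for the leaves.

Write $z=(x,y)\in\mathbb R^8\times\mathbb R^k$, $r=|x|$, $T=\partial E$ and $C_0=\partial K_0$. Taking complements if necessary, assume $E\subset K$. By (F4), $T$ lies in the open set $K$. Constants in this section may depend on $K$.

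By [HS, Theorem 2.1], there is a smooth minimizing boundary $S\subset K_0$ that meets each ray of $K_0$ exactly once, transversally. Outside a compact set, $S$ is the normal graph over $C_0$ of a function $f_1>0$. As $\lambda\to0$, the leaves $\lambda S$ converge smoothly to $C_0$ away from the origin.

Define $\tau$ on $K$ by $\tau=\log\lambda$ on $\lambda S\times\mathbb R^k$. We must show that $\tau$ is constant on $T$.

In this section $\nu$ is the unit normal of these leaves for which $s=x\cdot\nu>0$. The symbols $\nabla,\Delta$ denote the operators of the leaves, and
$$\mathcal Lg=\Delta g+2\nabla\log s\cdot\nabla g .$$

### Step 1. Estimates on the foliation

The link of $C_0$ is smooth, compact and connected. Let $\mu_1$ and $\phi_1>0$ be the first eigenvalue and eigenfunction of $-\Delta-|A|^2$ on it. Stability and Simons' estimate [Sim] give $-25/4\le\mu_1\le-6$. So the roots $\gamma_\pm$ of $\gamma(\gamma-5)=\mu_1$ lie in $[2,3]$.

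Every positive Jacobi field on $C_0\setminus\{0\}$ has the form
$$(a_-r^{-\gamma_-}+a_+r^{-\gamma_+})\phi_1,\qquad a_\pm\ge0 .$$
Indeed, positivity bounds each Fourier coefficient by a multiple of the first. Letting $r\to0$ and $r\to\infty$ eliminates the higher modes. Positivity also excludes a logarithmic term when $\gamma_-=\gamma_+$.

The function $s$ is a positive Jacobi field on $S$. By Harnack's inequality, normalized blow-downs of $s$ and of $f_1$ subconverge smoothly to fields of the above form. Hence, on $S$,
$$|\nabla\log s|\le C/r,\qquad x\cdot\nabla\log s\ge-3-o(1)\quad(r\to\infty). \tag{3}$$
Likewise, the graph function $f_\lambda(p)=\lambda f_1(p/\lambda)$ of $\lambda S$ satisfies
$$2\le\frac{\partial\log f_\lambda(p)}{\partial\log\lambda}\le5\qquad\text{when }\lambda/|p|\text{ is small}. \tag{4}$$

We have $D\tau=\nu/s$, and therefore $D_\nu\nu=-\nabla\log s$. It follows that, on $K$,
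$$\operatorname{div}\nu=0,\qquad|D\nu|\le C/r,\qquad|Ds|\le C,\qquad0<s\le r. \tag{5}$$

By (3), $\mathcal Lr^2=14+4x\cdot\nabla\log s\ge1$ on $S\setminus B_{R_0}$ for some $R_0$. This is where the dimension of $C_0$ matters.

Choose a smooth convex nondecreasing function $\chi$ that is a positive constant on $[0,R_0^2]$ and equals the identity on $[4R_0^2,\infty)$. Choose $w\in C_c^\infty(S)$ with $\mathcal Lw=1$ on $S\cap B_{3R_0}$, by solving a Dirichlet problem on a larger domain and cutting off. Let $Q$ be $\chi(r^2)$ plus a small positive multiple of $w$. Then $Q>0$ and $\mathcal LQ\ge c>0$ on $S$, and $Q=r^2$ outside a compact set.

Extend $Q$ to $K_0$ homogeneously of degree 2. It equals $r^2$ in a conical neighbourhood of $C_0$, so
$$cr^2\le Q\le Cr^2,\qquad|DQ|\le Cr,\qquad|D^2Q|\le C,\qquad\mathcal LQ\ge c. \tag{6}$$

### Step 2. A maximum principle on $T$

Suppose that $g$ is smooth and that $\pm\tau-g$, restricted to $T$, has a local minimum at a point where $r|Dg|\le1/2$. We claim that at this point
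$$\mathcal Lg\le C\big(|Dg|^2+r|Dg||D^2g|\big). \tag{7}$$

Consider the sign $+$. The point is regular by (F3). The vector $X=\nu-sDg=sD(\tau-g)$ is normal to $T$ there, and
$$\mathbf n=X/|X|=\nu-s\nabla g+O(s^2|Dg|^2).$$
Using (5), we get
$$\operatorname{div}_T\nu=-(\mathbf n-\nu)\cdot D_{\mathbf n}\nu=-\nabla s\cdot\nabla g+O(s|Dg|^2),$$
$$\operatorname{div}_T(sDg)=\nabla s\cdot\nabla g+s\Delta g+O(s|Dg|^2+s^2|Dg||D^2g|).$$
Since $T$ is minimal,
$$0\le\Delta_T(\tau-g)=s^{-1}\operatorname{div}_TX=-\mathcal Lg+O(|Dg|^2+r|Dg||D^2g|).$$
For the sign $-$, apply the same computation at the maximum of $\tau+g$. This proves (7).

Given $b\ge1$, $0<a\le1$, $0<\varepsilon<1$ and $R>0$, put
$$\ell(y)=\frac{R^2-|y|^2}R,\qquad g=a\Big(b\log\frac\ell R+\frac Q{\varepsilon\ell^2}\Big).$$
The set $T\cap\{|y|\le R,\ Q\le\varepsilon^2\ell^2\}$ is compact, and $\ell>0$ on it. On this set, (6) gives $r\le C\varepsilon\ell$ and
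$$|Dg|\le\frac{Cab}\ell,\qquad|D^2g|\le\frac{Ca(b+\varepsilon^{-1})}{\ell^2},\qquad\mathcal Lg\ge\frac{a(c\varepsilon^{-1}-Cb)}{\ell^2}.$$
The right side of (7) is thus at most $Cab^2/\ell^2$.

Fix $\varepsilon=\varepsilon(b)$ so small that, on this set, $r\le R$, $r|Dg|\le1/2$, and (7) fails. Then for $v=\pm\tau+\text{const}$, the minimum of $v-g$ over the set is attained on
$$\Sigma_R=T\cap\{|y|<R,\ Q=\varepsilon^2\ell^2\}.$$
A fixed point $z\in T$ belongs to the set for large $R$, and $g(z)\to0$ as $R\to\infty$. Consequently
$$v(z)\ge\limsup_{R\to\infty}\ \min_{\Sigma_R}\Big(v+ab\log\frac R\ell\Big)-a\qquad\text{for all }z\in T. \tag{8}$$

### Step 3. $\tau$ is bounded on $T$

Fix $M\geq2$ and $z=(x,y)\in T$. Suppose $e^{\tau(z)}/|x|$ is small enough, depending on $M$. Then in the region
$$\{(x',y'):\ |x|/M\le|x'|\le M|x|,\ |y'-y|\le M|x|\},$$
$T$ is a small normal graph over $\partial K$ of a function $f>0$. To see this, normalize so that $|x|=1$ and $y=0$. As $\tau(z)\to-\infty$, any limit of $E$ is nested with $K$ and its boundary touches $\partial K$. It equals $K$ by (F4), and (F2) applies.

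Apply (F5) to $f$ and to $f_\lambda$, where $\lambda=e^{\tau(z)}$. These functions agree at the foot point of $z$. By (4), we obtain
$$|\tau(z)-\tau(z')|\le C(M)\qquad\text{if }z,z'\in T,\quad|z-z'|\le M\min(|x|,|x'|), \tag{9}$$
provided $e^\tau/r$ is small at one of the two points. If it is small at neither, then $\tau=\log r+O(1)$ at both, and (9) holds as well.

There is $M_0$ such that every $z\in T$ admits $z'\in T$ with $|z'-z|\le M_0|x|$ and $|x'|\ge2|x|$. Otherwise $T\cap B_{M_0|x|}(z)$ would be covered by $CM_0^k$ balls of radius $|x|$. By (F1) this forces $M_0^{7+k}\le CM_0^k$, which is false for large $M_0$.

Iterate this step. If $R\ge|x|$, then in at most $1+\log_2(R/|x|)$ steps we reach a point of $T$ with $r\ge R$, at distance at most $2M_0R$ from $z$. In particular, for large $R$ we can fix $z_R=(x_R,y_R)\in T$ with $|x_R|\ge R$ and $|z_R|\le3M_0R$. Applying (9) along the chain gives a constant $b\ge1$ such that
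$$|\tau(z)-\tau(z_R)|\le b\big(1+\log(R/|x|)\big)\qquad\text{for }z\in T,\ |x|,|y|\le R.$$

Use this $b$ in Step 2. On $\Sigma_R$, $|x|$ is comparable to $\varepsilon\ell$. So (8), with $a=1$ and both signs, gives
$$\limsup_{R\to\infty}\tau(z_R)-C\le\tau(z)\le\liminf_{R\to\infty}\tau(z_R)+C\qquad\text{for all }z\in T.$$
Hence $\tau$ is bounded on $T$.

### Step 4. $\tau$ is constant on $T$

Suppose $\tau_0=\inf_T\tau<\tau_1=\sup_T\tau$. For some $i\in\{0,1\}$, the function $v=|\tau-\tau_i|$ satisfies $v(z_R)\ge(\tau_1-\tau_0)/2$ along a sequence $R\to\infty$. Put $\lambda=e^{\tau_i}$.

Since $\tau$ is bounded, the graphical description of Step 3 holds around $z_R$ for large $R$. With a fixed $M$, it covers $\Sigma_R\cap\{\ell\ge e^{-2}R\}$. By (4), $v$ is comparable there to $|f-f_\lambda|/f_\lambda$, and $f-f_\lambda$ has a sign. By (F5), $v\ge2a$ on this part of $\Sigma_R$, for some $a\in(0,1]$ independent of $R$.

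On the rest of $\Sigma_R$ we have $ab\log(R/\ell)\ge2a$. So (8) gives $\inf_Tv\ge a$, whereas $\inf_Tv=0$.

Thus $T$ lies in one connected leaf. It equals that leaf by the constancy theorem. ∎

## 4. Nested minimizers that are almost conical

In this section $k=m-8\ge1$. Part (b) of the next lemma is of the same kind as the cone-splitting statements in [CMS].

**Lemma 6.** Let $K$ be a nonflat minimizing cone with vertex $0$.

(a) A nonnegative Jacobi field on $\operatorname{reg}\partial K$ that is homogeneous of degree $\alpha\ge0$ vanishes.

(b) If $K'$ is a minimizing cone with vertex $y\in\partial K'$, nested with $K$, then $K'=K$ and $K$ is invariant under $\mathbb Ry$.

*Proof.* (a) A nonzero such field is positive, by (F4). On the regular part of the link it solves $\Delta\psi+q\psi=0$, where $q=|A|^2+\alpha(\alpha+m-3)$. The existence of a positive solution implies $\int q\zeta^2\le\int|\nabla\zeta|^2$ for compactly supported $\zeta$. By (F1) and (F3), the singular set of the link has zero capacity, so we may let $\zeta\to1$. This gives $A=0$, a contradiction.

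(b) Blowing down shows that $K'-y$ is nested with $K$. Hence $K'=K+y$ by (F4). By scaling, $K+ty$ is nested with $K$, in the same sense, for all $t>0$. So the degree-zero Jacobi field $y\cdot\nu$ has a sign, and it vanishes by (a). ∎

Fix a nested family $\mathcal F$ of $h$-minimizers in $U$. A *marked point* is a point $y$ together with a choice of $E_y\in\mathcal F$ such that $y\in\partial E_y$. Write
$$\theta(y,r)=\theta_{E_y}(y,r),\qquad G_\eta(y,r)=\theta(y,r/\eta)-\theta(y,\eta r).$$
Call $y$ *$\eta$-critical at scale $r$* if
$$B_{r/\eta}(y)\subset U,\qquad|h|r\le\eta,\qquad\mathbf r(E_y,y)\le\eta r .$$

Suppose $y_j\to y$ are $\eta_j$-critical at scale 1, for possibly different families, and $\eta_j\to0$. By (F2), $E_{y_j}$ subconverges to an entire minimizer that is singular at $y$. If also $G_{\eta_j}(y_j,1)\to0$, then by (F1) the limit is a nonflat cone with vertex $y$.

The next lemma replaces the $L^2$ approximation theorem of [NV2]. The difference is that the two points may lie on different hypersurfaces.

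**Lemma 7.** There is $\kappa=\kappa(m)\in(0,1)$ with the following property. If $y$ is $\kappa$-critical at scale $r$, there is an affine $k$-plane $V$ such that
$$\kappa\operatorname{dist}(y',V)^2\le r^2\big(G_\kappa(y,r)+G_\kappa(y',r)\big)$$
for every marked point $y'\in B_{2r}(y)$ that is $\kappa$-critical at scale $r$.

*Proof.* Suppose this fails for a sequence $\kappa_j\to0$. Normalize so that $r=1$ and $y=0$, with marking $E_j$. Failure for any one plane through $0$ gives $G_{\kappa_j}(0,1)\le4\kappa_j$. So, along a subsequence, $E_j$ converges to a nonflat cone $K$.

*Choice of the plane.* By (F3), there are regular points $z^1,\dots,z^8$ of $\partial K$ with linearly independent normals. Choose $z^a_j\in\partial E_j$ tending to $z^a$. Let $V_j$ be the orthogonal complement of the eight normals $\nu_j(z_j^a)$.

Let $y_j'$, with marking $E_j'$, violate the inequality for $V_j$. Put
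$$\epsilon_j^2=G_{\kappa_j}(0,1)+G_{\kappa_j}(y_j',1),\qquad g_j=y_j'\cdot\nu_j .$$
Then $g_j$ is a Jacobi field on $\operatorname{reg}\partial E_j$, and
$$\epsilon_j<\sqrt{\kappa_j}\,\operatorname{dist}(y_j',V_j)\le C\sqrt{\kappa_j}\,\max_a|g_j(z_j^a)|. \tag{10}$$
In particular $\epsilon_j\to0$. Along a subsequence, $y_j'\to y'$ and $E_j'$ converges to a cone with vertex $y'$. By Lemma 6(b), this cone is $K$, and $K$ is invariant under $\mathbb Ry'$.

*Linearization.* The following estimates hold on each compact subset of $\operatorname{reg}\partial K$, which we identify with the nearby part of $\partial E_j$.

There $\partial E'_j$ is the normal graph over $\partial E_j$ of a function $\phi_j$ of one sign. Put $\delta_j=\phi_j(z_j^1)\to0$. By (F5), $\phi_j$ and its derivatives are $O(|\delta_j|)$.

Let $f_j=z\cdot\nu_j$. Let $f_j'=(z'-y_j')\cdot\nu_j'$, evaluated at the point $z'=z+\phi_j\nu_j$ of $\partial E_j'$. By (F1), both functions are $O(\epsilon_j)$ in $L^2$. Since $\nu_j'=\nu_j-\nabla\phi_j+O(\delta_j^2)$, we have
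$$g_j=\phi_j-(z-y_j')\cdot\nabla\phi_j+f_j-f_j'+O(\delta_j^2). \tag{11}$$
The symmetry of the second fundamental form gives the exact identity
$$z\cdot\nabla g_j=y_j'\cdot\nabla f_j. \tag{12}$$

By (11) and interior estimates for Jacobi fields, $g_j$ and its derivatives are $O(\epsilon_j+|\delta_j|)$. Comparison with (10) shows that $\delta_j\ne0$ and $\epsilon_j/\delta_j\to0$.

Along a subsequence, therefore, $\phi_j/\delta_j\to\phi>0$ and $g_j/\delta_j\to g$, where $\phi$ and $g$ are Jacobi fields on $\operatorname{reg}\partial K$. Divide (11) and (12) by $\delta_j$ and pass to the limit in distributions. This gives
$$g=\phi-(z-y')\cdot\nabla\phi,\qquad z\cdot\nabla g=0 .$$

*Contradiction.* For $w\in\operatorname{reg}\partial K$, these identities say that
$$\frac d{dt}\,\frac{\phi(y'+tw)}t=-\frac{g(w+y'/t)}{t^2}.$$
So, as $t\to\infty$, $\phi(y'+tw)/t$ converges locally uniformly to a nonnegative Jacobi field of degree one. It vanishes by Lemma 6(a). Hence
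$$\phi(y'+tw)=t\int_t^\infty g(w+y'/s)\,\frac{ds}{s^2}. \tag{13}$$
The right side tends to $g(w)$ as $t\to\infty$, so $g\ge0$. Since $g$ has degree zero, Lemma 6(a) gives $g=0$. Then (13) gives $\phi=0$, a contradiction. ∎

Let $\mu$ be a finite measure carried by measurably marked points, and suppose those in $B_t(x)$ are $\kappa$-critical at scale $t$. Apply Lemma 7 at a point of $B_t(x)$ where $G_\kappa(\cdot,t)$ is at most its average over that ball. This gives
$$\beta_\mu(x,t)^2\le\frac2\kappa\,t^{-k}\int_{B_t(x)}G_\kappa(y,t)\,d\mu(y). \tag{14}$$
Also, by monotonicity,
$$\int_{t_1}^{t_2}G_\kappa(y,t)\frac{dt}t\le2\log\frac1\kappa\ \big(\theta(y,t_2/\kappa)-\theta(y,\kappa t_1)\big). \tag{15}$$

**Lemma 8.** Given $\rho,\sigma\in(0,1)$, the following holds for all sufficiently small $\eta>0$, depending on $m,\rho,\sigma$. Let $y,y_0,\dots,y_k$ lie in a ball of radius $2r$ and be $\eta$-critical at scale $r$. Suppose that:

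* for $i\ge1$, $y_i$ is at distance at least $\rho r$ from the affine span of $y_0,\dots,y_{i-1}$;
* for some $\Theta$, we have $\Theta-\eta\le\theta(y_i,\eta r)\le\theta(y_i,r/\eta)\le\Theta$ for all $i$.

Then $\theta(y,\sigma r)\ge\Theta-\sigma$.

*Proof.* Take counterexamples with $\eta\to0$, $r=1$ and $y_0=0$, and pass to a subsequence. The sets $E_{y_i}$ converge to nested nonflat cones whose vertices span a $k$-plane. By Lemma 6(b), they all equal one cone $K=K_0\times\mathbb R^k$, with $K_0\subset\mathbb R^8$. Its density is the limit of $\Theta$.

The sets $E_y$ converge to an entire minimizer that is nested with $K$ and singular at $\lim y$. By Theorem 5, this minimizer is $K$. Thus $\lim y\in\operatorname{sing}\partial K=\{0\}\times\mathbb R^k$. So $\theta(y,\sigma)$ also converges to the density of $K$, a contradiction. ∎

## 5. Proof of Theorem 4

The strategy of packing estimates and density drops is that of Naber and Valtorta [NV1, NV2].

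Products with Euclidean spaces preserve minimality and regularity scales. For the volume estimate we may therefore assume $k=m-8\ge1$.

**Lemma 9.** There are $\delta,C_1>0$, depending only on $m$, with the following property. Let $y_i$ be finitely many marked points in a ball of radius $\ell$, and let the balls $B_{r_i}(y_i)$, $0<r_i\le\ell$, be disjoint. Suppose that each $y_i$ is $\kappa$-critical at all scales in $[r_i/2,4\ell]$, and that
$$\theta(y_i,4\ell/\kappa)-\theta(y_i,\kappa r_i/2)\le\delta.$$
Then $\sum r_i^k\le C_1\ell^k$.

*Proof.* We may assume there are at least two points. Put $\mu=\sum\omega_kr_i^k\delta_{y_i}$. Call a ball *crowded* if it contains at least two of the $y_i$. Every $y_i$ in a crowded ball of radius $t$ has $r_i\le2t$. On other balls, $\beta_\mu=0$.

Let $M<\infty$ be the supremum of $t^{-k}\mu(B_t(x))$ over crowded balls. It is unchanged if we require $t\le\ell$.

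Let $s\le r\le4\ell$. Suppose that $y\in B_r(x)$ and that $B_s(y)$ is crowded and contains $y_i$. Then $s\ge r_i/2$, and both $B_{2s}(y_i)$ and $B_{2r}(x)$ are crowded. So (14), Fubini's theorem and (15) show that the left side below is zero unless $B_{2r}(x)$ is crowded, in which case
$$\int_{B_r(x)}\int_0^r\beta_\mu(y,s)^2\frac{ds}s\,d\mu\le CM\sum_{y_i\in B_{2r}(x)}r_i^k\int_{r_i/2}^{4\ell}G_\kappa(y_i,s)\frac{ds}s\le C\delta M^2r^k .$$

Now restrict $\mu$ to a crowded ball $B_t(x)$ with $t\le\ell$. The corresponding balls $B_{r_i}(y_i)$ lie in $B_{4t}(x)$, so (R1) applies after rescaling by $2t$. Taking the supremum gives $M\le C\max(1,\sqrt\delta M)$. For small $\delta$ this implies $M\le C$. ∎

### The volume estimate

We fix the constants in the following order.

* $\rho=\rho(m)\le1/10$ is a small number specified below.
* $\sigma=\min(\delta,\kappa\rho/16)$.
* $\eta\le\kappa/16$ is given by Lemma 8.
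* $q$ is a positive integer with $\rho^q\le\eta^2$.

Put $\ell_j=\eta\rho^j$. It suffices to treat $r\le\eta^2$. Choose $J$ with $\eta\ell_{J+1}<r\le\eta\ell_J$.

Let $Y$ be a maximal $\ell_J$-separated subset of $\mathcal S_r$. Mark each $y\in Y$ so that $\mathbf r(E_y,y)\le r$. These points are $\eta$-critical at all scales in $[\ell_J,\ell_0]$, and $\kappa$-critical at all scales in $[\ell_J/16,16\ell_0]$. Since $B_r(\mathcal S_r)\subset B_{2\ell_J}(Y)$, it suffices to prove that $\#Y\le C\ell_J^{-k}$.

Define $\Phi(\Theta)$ as the maximum of $(\ell_J/\ell_j)^k\,\#Y'$ over all $0\le j\le J$ and all $Y'\subset Y$ such that
$$\operatorname{diam}Y'<\ell_j,\qquad\theta(y,\ell_j/\eta)\le\Theta\quad\text{for }y\in Y'. \tag{16}$$
This is finite, and it is zero for $\Theta<1$. We claim that
$$\Phi(\Theta)\le\tfrac12\Phi(\Theta)+C(m)\big(1+\Phi(\Theta-\eta)\big). \tag{17}$$
A bounded number of iterations of (17) gives $\Phi(\Theta_m)\le C(m)$. Covering $B_1$ by sets of diameter less than $\ell_0$ then finishes the proof.

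*Cells.* To prove (17), fix a nonempty $Y'$ satisfying (16). We use the standard construction of Christ cubes. Choose sets $Y_j\subset\dots\subset Y_J=Y'$, with $Y_i$ maximal $\ell_i$-separated in $Y'$. Assign to each point of $Y_{i+1}$ a nearest point of $Y_i$ as its parent.

For $z\in Y_i$, the *cell* $P(i,z)$ is the set of descendants of $z$ in $Y_J$. Then
$$Y'\cap B_{\ell_i/4}(z)\subset P(i,z)\subset B_{2\ell_i}(z). \tag{18}$$
The second inclusion follows by summing a geometric series. For the first, when $i<J$, the level-$(i+1)$ ancestor of a point of $Y'\cap B_{\ell_i/4}(z)$ is within $\ell_i/4+2\ell_{i+1}<\ell_i/2$ of $z$, so its parent is $z$.

Call a point $y$ of a level-$i$ cell *high* if $\theta(y,\eta\ell_i)\ge\Theta-\eta$. Call the cell *good* if $i<J$ and its high points do not lie in the $\rho\ell_i$-neighbourhood of any affine $(k-1)$-plane. In a good cell we can choose high points $y_0,\dots,y_k$ as in Lemma 8. So every point $y$ of a good cell satisfies
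$$\theta(y,\sigma\ell_i)\ge\Theta-\sigma. \tag{19}$$

*Stopping.* Start from the single cell of level $j$. Subdivide good cells, and stop at cells that are not good. This partitions $Y'$ into cells $P(i_a,z_a)$. We claim that
$$\sum_a\ell_{i_a}^k\le C_2\,\ell_j^k, \tag{20}$$
where $C_2=C_2(m)$ does not depend on $\rho$.

This is trivial if the first cell is not good. Otherwise put $r_a=\ell_{i_a}/8$. The balls $B_{r_a}(z_a)$ are disjoint by (18). Each stopped cell has a good parent, and $\kappa r_a/2\ge\sigma\ell_{i_a-1}$. So (16) and (19) give
$$\theta(z_a,4\ell_j/\kappa)-\theta(z_a,\kappa r_a/2)\le\sigma\le\delta .$$
Lemma 9 now proves (20).

*Counting.* Consider a stopped cell $P$ of level $i$. If $i+q>J$, then $P$ has at most $C(m,\rho,q)$ points. Otherwise we split it into two parts.

* Its high points lie near a $(k-1)$-plane. They can be divided into $C_3(m)\rho^{1-k}$ sets of diameter less than $\ell_{i+1}$, each satisfying (16) at level $i+1$.
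* Its other points can be divided into $C(m,\rho,q)$ sets of diameter less than $\ell_{i+q}$. Since $\ell_{i+q}/\eta\le\eta\ell_i$, each of these satisfies (16) at level $i+q$, with $\Theta-\eta$ in place of $\Theta$.

In all cases,
$$\ell_J^k\,\#P\le\ell_i^k\Big(C_3\,\rho\,\Phi(\Theta)+C(m,\rho,q)\big(1+\Phi(\Theta-\eta)\big)\Big).$$
Choose $\rho$ so that $C_2C_3\rho\le1/2$. Summing over the stopped cells and using (20) gives (17).

### Rectifiability

For $m=8$, the volume estimate says that $\mathcal S_0$ is finite. Let $m\ge9$. Replace $\mathcal F$ by its closure in $L^1(B_2)$, which is compact and still nested. By (F2), $\mathcal S_0$ is then relatively closed in $B_1$.

Let $\mu$ be the restriction of $\mathcal H^k$ to $\mathcal S_0$. The rescaled volume estimate gives $\mu(B_t(x))\le Ct^k$ for all balls.

Mark each $y\in\mathcal S_0$ by the smallest member of $\mathcal F$ that is singular at $y$. This marking is Borel, because $y\mapsto|E_y|$ is lower semicontinuous and $E\mapsto|E|$ embeds $\mathcal F$ in $\mathbb R$. Each such $y$ is $\kappa$-critical at all scales $t\le\kappa$. By (14), Fubini's theorem and (15),
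$$\int\!\!\int_0^\kappa\beta_\mu(x,t)^2\frac{dt}t\,d\mu(x)\le C\int\!\!\int_0^\kappa G_\kappa(y,t)\frac{dt}t\,d\mu(y)\le C\mu(B_1)<\infty .$$
Now (R2) applies. ∎

## 6. Application to graphs

Let $u$ solve (1). Extend $N_u$ to $\Omega\times\mathbb R$, independently of $x_{n+1}$. This is a unit vector field with divergence $-nH$. By the divergence theorem, the subgraphs
$$E_t=\{x_{n+1}<u(x)+t\},\qquad t\in\mathbb R,$$
form a nested family $\mathcal F_u$ of $nH$-minimizers in $\Omega\times\mathbb R$. Put
$$\mathbf r_u(x)=\mathbf r\big(E_0,(x,u(x))\big),\qquad\varrho_u(x)=\inf_{x'\in\Omega}\big(\mathbf r_u(x')+|x-x'|\big).$$
The function $\varrho_u$ is positive and $1$-Lipschitz, or identically $+\infty$.

### Proof of Theorem 1

**The volume bound.** Integrating (1) over $B_{2R}$ gives $|H|\le1/(2R)$. The set of points at which some member of $\mathcal F_u$ has regularity scale at most $r$ is $\{\mathbf r_u\le r\}\times\mathbb R$.

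Cover $B_{3R/2}\times[0,R]$ by $C(n)$ balls of radius $c(n)R$, and apply Theorem 4 in each. Dividing by the height $R$, we obtain
$$|\{\varrho_u<r\}\cap B_R|\le C(n)R^{n-8}r^8. \tag{21}$$
This holds for all $r>0$, since it is trivial for $r\ge c(n)R$.

**The pointwise bound.** Write $N=N_u$ and $v=N\cdot e_{n+1}$, and let $\nabla$ be the gradient on the graph. The function $v$ is a positive Jacobi field. Harnack's inequality and interior estimates at the regularity scale give
$$|A|+|\nabla\log v|\le C/\mathbf r_u. \tag{22}$$

Let $\mathsf A$ be the differential of the Gauss map of the graph, extended to $\mathbb R^{n+1}$ by $\mathsf AN=0$. It is symmetric, has trace $-nH$, and satisfies $\mathsf Ae_{n+1}=\nabla v$.

A horizontal vector $\xi$ lifts to the tangent vector $\xi-v^{-1}(N\cdot\xi)e_{n+1}$. Therefore
$$D_\xi N=\mathsf A\xi-(N\cdot\xi)\nabla\log v. \tag{23}$$
Together with (22), this gives
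$$|DN|\le C/\mathbf r_u\le C/\varrho_u. \tag{24}$$
Estimate (2) follows from (21) and (24).

**The case $n\le7$.** Suppose $B_{2R}(x)\subset\Omega$ and $\varrho=\varrho_u(x)\le R$. Then $\varrho_u<2\varrho$ on $B_\varrho(x)$, so (21) gives $\varrho^n\le CR^{n-8}\varrho^8$. Hence
$$\varrho_u\ge c\operatorname{dist}(\cdot,\partial\Omega), \tag{25}$$
and the Lipschitz bound follows from (24).

Sharpness is proved at the end of this section. ∎

### Proof of Theorem 3

Put $d=\operatorname{dist}(c(s),\partial\Omega)$ and $\xi=c'(s)$. We have $0<v\le e$ and $|N\cdot\xi|\le e$. By (22) and (25),
$$|\mathsf A\nu|=|\mathsf A(\nu-N)|\le Ce/d,\qquad|\mathsf Ae_3|=|\nabla v|\le Ce/d .$$
So, in the orthonormal basis $(\xi,\nu,e_3)$, every entry of the symmetric matrix $\mathsf A$ except the $(\xi,\xi)$ entry is $O(e/d)$. Its trace is $-2H$, and therefore
$$\mathsf A\xi=-2H\xi+O(e/d).$$
Since $\nu'=-2H\xi$, formula (23) gives $|(N\circ c-\nu)'|\le Ce/d$. Thus $|(\log e)'|\le C/d$, and we integrate. ∎

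### Proof of Theorem 2

By (F2), the $nH$-minimizers in $\Omega\times\mathbb R$ form a compact metrizable space under $L^1_{\rm loc}$ convergence. Pass to a subsequence along which:

* the closures of the families $\mathcal F_{u_j}$ converge in Hausdorff distance to a family $\mathcal F$;
* the functions $\varrho_{u_j}$ converge locally uniformly to a function $\varrho$, possibly identically $+\infty$.

The family $\mathcal F$ is nested, because any two of its members are limits along the same sequence. It is also invariant under vertical translations. Put $Z=\{\varrho=0\}$.

**Item 1.** By Fatou's lemma, $\varrho$ satisfies (21). In particular $|Z|=0$. By (24) and the Arzelà–Ascoli theorem, a further subsequence of $N_{u_j}$ converges locally uniformly on $\Omega\setminus Z$. The limit $N$ is locally Lipschitz with $|DN|\le C/\varrho$, so it satisfies (2). Estimate (2) bounds $N_{u_j}$ in $W^{1,p}_{\rm loc}(\Omega)$ for $p<8$, which gives the weak convergence.

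**Item 2.** The inclusion $B_r(Z)\cap\Omega\subset\{\varrho<r\}$ gives the volume bound. This bound implies the claims for $n\le8$.

If $x\in Z$, there are $x_j\to x$ with $\mathbf r_{u_j}(x_j)\to0$. The members of $\mathcal F_{u_j}$ whose boundaries contain $(x_j,0)$ subconverge to a member of $\mathcal F$ that is singular at $(x,0)$. By Theorem 4, $Z\times\mathbb R$ is $(n-7)$-rectifiable. Almost every horizontal slice of it is then $(n-8)$-rectifiable [Fe, 3.2.22], and every slice is a copy of $Z$.

**Item 3.** On the open set $\Omega\setminus\mathcal D$, the gradients $Du_j$ converge locally uniformly. Elliptic estimates give smooth convergence.

**Item 4.** Let $x\in\mathcal D\setminus Z$. Let $E$ be a subsequential limit of the members of $\mathcal F_{u_j}$ whose boundaries contain $(x,0)$. Over $\Omega\setminus Z$, the boundary $\partial E$ is smooth by (F2), and its normal at $(x',t)$ is $N(x')$.

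Consider the component through $(x,0)$ of this part of $\partial E$. On it, the nonnegative Jacobi field $N\cdot e_{n+1}$ has a zero, so it vanishes identically. The component is therefore $\Gamma\times\mathbb R$, where $\Gamma\subset\mathcal D\setminus Z$ has the stated properties.

Each such $\Gamma$ is an integral hypersurface of a locally Lipschitz hyperplane field, namely the one orthogonal to the horizontal part of $N$. By uniqueness for ordinary differential equations, two of them that meet agree near each common point. Being connected and closed in $\Omega\setminus Z$, they coincide.

For density, let $B=B_{2r}(x)\Subset\Omega$ satisfy $\mathcal D\cap B\subset Z$. We show that $x\notin\mathcal D$. The set $B\setminus Z$ is connected, because $\mathcal H^{n-1}(Z)=0$. So $u_j-c_j$ converges locally uniformly there, for suitable constants $c_j$.

Suppose that $|u_j(x_j)-c_j|\to\infty$ along a subsequence, with $x_j\in B_r(x)$. The subgraphs of $u_j-u_j(x_j)$ would subconverge to a minimizer whose boundary over $B$ is nonempty and lies in $Z\times\mathbb R$. This set is $\mathcal H^n$-null, which contradicts (F1).

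So $u_j-c_j$ is uniformly bounded on $B_r(x)$. The interior gradient estimate [GT, Chapter 16] and Schauder theory then bound all derivatives of $u_j$ near $x$. Hence $x\notin\mathcal D$. ∎

### Sharpness

Let $w$ be a nonaffine entire solution of the minimal surface equation on $\mathbb R^8$ [BDG], with $w(0)=0$. On $\mathbb R^8\times\mathbb R^{n-8}$ put
$$u_j(x,y)=w(jx)/j.$$
Since $|DN_w|>c>0$ on some ball, for large $j$ we have
$$|\{|DN_{u_j}|>cj\}\cap B_1|\ge c'j^{-8}.$$
So the exponent in (2) is optimal. The maps $N_{u_j}$ have no subsequence that is equicontinuous at a point of $\{0\}\times\mathbb R^{n-8}$. Hence this plane lies in $Z$.

Finally, $\int_{B_1}|DN_{u_j}|^8\to\infty$. By scaling, it suffices to show that $\int_{\mathbb R^8}|DN_w|^8=\infty$.

Suppose this integral is finite, and take $n=8$. Then $DN_{u_j}\to0$ in $L^8_{\rm loc}(\mathbb R^8\setminus\{0\})$, so the limit $N$ of Theorem 2 is constant. The subgraphs of $u_j$ then subconverge to a minimizer with almost everywhere constant normal, that is, a half-space. So the graph of $w$ has density one at infinity. By monotonicity it is a hyperplane, a contradiction. ∎
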